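\documentclass[12pt,leqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{fullpage}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\HH}{\mathbb H}
\newcommand{\OO}{\mathcal O}
\newcommand{\MM}{\mathcal M}
\newcommand{\PP}{\mathcal P}
\newcommand{\p}{\mathfrak p}
\newcommand{\q}{\mathfrak q}
\newcommand{\m}{\mathfrak m}
\newcommand{\N}{\mathrm N}
\newcommand{\eps}{\varepsilon}
\newcommand{\nrd}{\operatorname{nrd}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\dist}{\operatorname{dist}}
\renewcommand{\Re}{\operatorname{Re}}

\theoremstyle{plain}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{cor}[theo]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[theo]{Remark}
\theoremstyle{definition}
\newtheorem{defn}[theo]{Definition}

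\title{Hecke--Maass forms restricted to a totally geodesic surface}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\phi$ be an $L^2$-normalized Hecke--Maass form with spectral parameter $t$ on a compact congruence arithmetic hyperbolic $3$-manifold, and let $Y$ be a totally geodesic disc of radius $1$. We prove the optimal bound
$$\int_Y|\phi|^2\ll t^{\eps},$$
uniformly in $Y$, for all but $O_\eps(\log\log T)$ of the roughly $T^3$ forms with $t\le T$. For every form we bound the $L^2$ norm on $Y$ by $t^{1/8+\eps}$, and by $t^{1/12+\eps}$ on a closed surface. The best exponent known before was $1/4-1/1220$.
\end{abstract}
\maketitle

\section{Introduction}

This paper concerns the size of an arithmetic eigenfunction along a totally geodesic surface. Let $E$ be a number field with exactly one complex place, and let $D$ be a quaternion division algebra over $E$ ramified at all real places. Let $X$ be a congruence quotient of hyperbolic $3$-space $\HH^3$ attached to $D$. It is compact. Let $\phi$ be a Hecke--Maass form on $X$, so that $\phi$ is an eigenfunction of the Hecke operators and
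$$\Delta\phi+(1+t^2)\phi=0,\qquad \int_X|\phi|^2=1 .$$
We always assume $t\ge2$. Let $Y$ be a disc of radius $1$ in a geodesic plane of $\HH^3$. We pull $\phi$ back to $\HH^3$ and study
\begin{equation}
\|\phi\|_Y=\Big(\int_Y|\phi|^2\Big)^{1/2}.
\end{equation}
The mean of $\|\phi\|_Y^2$ over all positions of $Y$ is a positive constant. So in the bound
\begin{equation}\label{conj}
\sup_Y\|\phi\|_Y\ll_{X,\eps}t^{\eps}
\end{equation}
the exponent cannot be lowered. The restriction problem for $X$ is to prove \eqref{conj}.

The plane containing $Y$ may close up in $X$. Then $E$ has a subfield $F$ of index $2$, and one is restricting an automorphic form from a quaternion algebra over $E$ to one over $F$. By Ichino's formula \cite{Ich}, the spectral coefficients of the restriction are governed by central values of twisted triple product $L$-functions, and a bound $t^\eps$ is a statement of Lindel\"of type on average. For a general $Y$ no such formula is available, and we do not use one.

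\subsection{Restriction norms and Hecke operators}

The starting point is the local bound of Burq, G\'erard and Tzvetkov \cite{BGT}. On any compact manifold, an eigenfunction of frequency $t$ has $L^2$ norm $O(t^{1/4})$ on a hypersurface. This is attained on the sphere.

Much more is expected of arithmetic eigenfunctions; see Sarnak's letter \cite{Sar}. Bounds of strength $t^\eps$ are known for certain submanifolds adapted to a cusp, for instance by Ghosh, Reznikov and Sarnak \cite{GRS} and by Li and Young \cite{LY}. For submanifolds in arbitrary position, the main tool is the amplification method of Iwaniec and Sarnak \cite{IS}. With it Marshall \cite{Mar} obtained the exponent $3/14$ for geodesic segments on compact arithmetic surfaces.

Surfaces in a $3$-manifold present a further difficulty. A Hecke translate of $Y$ often crosses $Y$ along a geodesic, and an eigenfunction could concentrate along that geodesic. Shem-Tov and Silberman \cite{SS} met the same difficulty in their proof of arithmetic quantum unique ergodicity for $3$-manifolds, where a qualitative estimate suffices. The first power saving is due to Hou \cite{Hou}, who proved
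\begin{equation}\label{hou}
\|\phi\|_Y\ll t^{1/4-1/1220+\eps}.
\end{equation}
We know of no improvement of \eqref{hou}, even for closed surfaces. For one fixed $Y$, the local Weyl law gives $\|\phi\|_Y\le t^\eps$ outside a set of $O(T^{3-2\eps})$ forms with $t\le T$, but that set depends on $Y$.

\subsection{Main results and organization}

Our first goal is to prove \eqref{conj} outside an exceptional set of forms which is very small and does not depend on $Y$. Our second goal is to improve \eqref{hou} for all forms. The results are stated precisely in Theorem \ref{main} and summarized in the following table.
\medskip

\begin{center}
\begin{tabular}{|l|l|c|}
\hline
Forms $\phi$ & Surfaces $Y$ & Bound for $\|\phi\|_Y$\\ \hline
all but $O_\eps(\log\log T)$ with $t\le T$ & all, uniformly & $t^{\eps}$\\ \hline
all & all, uniformly & $t^{1/8+\eps}$\\ \hline
all & a fixed closed surface & $t^{1/12+\eps}$\\ \hline
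\end{tabular}
\end{center}
\medskip

All three are unconditional. We do not prove that the exceptional set in the first row is finite. A form can belong to it only if its adjoint $L$-function has a zero within $O_\eps(1/\log t)$ of $s=1$. So the Riemann hypothesis for these $L$-functions, or any fixed zero-free disc around $1$, gives \eqref{conj} for all forms. The second row also improves Hou's bound $t^{-1/20+\eps}$ for the Kakeya--Nikodym norm to $t^{-1/8+\eps}$ (Corollary \ref{KN}).

In Section 2 we fix notation and define $\MM(\delta)$. It measures how much mass a Hecke eigenfunction on the frame bundle can give to the geodesics within $\delta$ of the plane. In Section 3 we show that
$$\|\phi\|_Y^2\ll\Big(1+\sup_{\delta\ge t^{-1/2}}\MM(\delta)/\delta\Big)\log t .$$
After this the Laplacian plays no further part in the amplification, and there are no oscillatory integrals to estimate.

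Section 4 gives two amplification inequalities, and Section 5 counts the Hecke returns that occur in them. The main count is Proposition \ref{count1}. We do not try to avoid the translates that cross $Y$. We show instead that, up to a factor $L^\eps$, no geodesic is close to more translates than volume predicts. The proof uses the height functions of Eskin, Margulis and Mozes \cite{EMM}.

Section 6 deduces bounds for $\MM(\delta)$. The optimal one needs a lower bound for Hecke eigenvalues, which Section 7 supplies for almost all forms. We assemble the results in Section 8. Appendix A contains a lemma on an ordinary differential equation.

\section{Hecke operators and geodesic planes}

Implied constants may depend on $X$ and $\eps$. They do not depend on $\phi$, and they depend on $Y$ only in the statements about closed surfaces.

\subsection{Hecke operators}\label{setup}

Regard $E$ as a subfield of $\C$ through its complex place, and identify $D\otimes_E\C$ with $M_2(\C)$. Put $G=\mathrm{PGL}_2(\C)$ and $K=\mathrm{PU}(2)$, so that $\HH^3=G/K$. Let $D_f^\times$ be the group of finite ideles of $D$. Let $\OO$ be a maximal order and $U=\prod U_\p$ an open subgroup of $\prod\OO_\p^\times$. Define
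$$\tilde X=D^\times\backslash(G\times D_f^\times/U),\qquad X=\tilde X/K .$$
Then $X$ is a finite union of compact hyperbolic orbifolds. The group $Z=E^\times\cap U$ has finite index in the unit group of $E$.

Let $S$ be a finite set of primes outside which $D$ splits and $U_\p=\OO_\p^\times$. All primes below lie outside $S$. For $\p$ of norm $q$ with uniformizer $\varpi$, put $\alpha_\p=\diag(\varpi,1)$ and $\beta_\p=\diag(\varpi,\varpi^{-1})$. Write $[a]$ for the operator on $L^2(\tilde X)$ defined by the double coset $UaU$, and set
$$T_\p=q^{-1/2}[\alpha_\p],\qquad R_\p=q^{-1}[\beta_\p],\qquad R_\p'=q^{-2}[\beta_\p^2].$$
These operators commute with one another and with their adjoints, and the last two are self-adjoint. Counting paths in the Bruhat--Tits tree gives
\begin{equation}\label{hecke}
T_\p T_\p^*=R_\p+1+q^{-1},\qquad R_\p^2=R_\p'+(1-q^{-1})R_\p+1+q^{-1}.
\end{equation}
Since $(1-q^{-1})R_\p\le\frac12(R_\p^2+1)$, we obtain the operator inequality
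\begin{equation}\label{Rsq}
R_\p^2\le2R_\p'+4 .
\end{equation}

A Hecke--Maass form $\phi$ satisfies $T_\p\phi=\lambda(\p)\phi$ for all $\p\notin S$. We put
$$A(L)=\sum_{L<\N\p\le2L}|\lambda(\p)| .$$

\subsection{Geodesics near a plane}

After conjugating $U$ and $\OO$ we may assume that $Y$ maps to the identity component of $X$. We may also assume that the center of $Y$ lies in a fixed compact subset of $\HH^3$. Let $\Sigma$ be the plane containing $Y$. Its boundary circle is $C=g_0\mathbb P^1(\R)$, with $g_0$ in a fixed compact set. Using $g_0$ we identify $\partial\HH^3$ with the unit sphere in $\R^3$, so that $C$ is the equator $\omega_3=0$.

An element $g\in G$ determines a unit tangent vector at $gK$, pointing along the geodesic from $g0$ to $g\infty$. Fix a sufficiently large compact set $\Omega\subset G$.

\begin{defn}
For $\delta>0$ let
$$B_\delta=\{g\in\Omega:\ \dist(g0,C)\le\delta,\ \dist(g\infty,C)\le\delta\},\qquad
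\MM(\delta)=\sup_f\int_{B_\delta}|f(g,1)|^2dg .$$
The supremum is over unit vectors $f\in L^2(\tilde X)$ with $T_\p f=\lambda(\p)f$ for all $\p\notin S$.
\end{defn}

The function $\MM$ is nondecreasing and bounded. For small $\delta$, cut the $\delta$-neighborhood of $C$ along meridians into $\asymp1/\delta$ equal cells. A \emph{tube} is the set of $g\in\Omega$ with $g0$ in one given cell and $g\infty$ in another. Thus $B_\delta$ is the disjoint union of $O(\delta^{-2})$ tubes.

For $\gamma\in G$, the circle $\gamma C$ is cut out by an affine function $\ell_\gamma=\ell_0+\ell_1\omega_1+\ell_2\omega_2+\ell_3\omega_3$ with $\ell_1^2+\ell_2^2+\ell_3^2-\ell_0^2=1$. Put $\theta(\gamma)=|\ell_0|+|\ell_1|+|\ell_2|$. It vanishes exactly when $\gamma\Sigma=\Sigma$.

\begin{lem}\label{geom}
\begin{enumerate}
\item A tube is covered by $O(\delta^{-2})$ balls of radius $\delta$.
\item For $\rho\le\theta\ll1$, the set $\{\gamma\in\Omega\Omega^{-1}:\theta(\gamma)\le\theta\}$ is covered by $O(\theta^3\rho^{-6})$ balls of radius $\rho$.
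\item The set $B_\delta\cap\gamma B_\delta$ meets $O(\theta(\gamma)^{-2})$ tubes.
\end{enumerate}
\end{lem}

\begin{proof}
The group $G$ has dimension $6$. The maps $g\mapsto(g0,g\infty)$ and $\gamma\mapsto\pm\ell_\gamma$ are submersions onto manifolds of dimension $4$ and $3$. The condition $\theta(\gamma)\le\theta$ puts $\ell_\gamma$ within $O(\theta)$ of $\pm\omega_3$. This gives (1) and (2).

For (3) we may assume $\gamma\in\Omega\Omega^{-1}$, so that $\theta=\theta(\gamma)\ll1$. We may also assume that $\delta/\theta$ is small, since there are only $O(\delta^{-2})$ tubes. The endpoints of any $g\in B_\delta\cap\gamma B_\delta$ lie within $\delta$ of points of $C$ where $\ell_\gamma=O(\delta)$. Let $b,b'$ be such points for one $g$. Their distance is $\gg1$ because $g\in\Omega$.

Let $p$ be a trigonometric polynomial on $C$ of degree $1$ and norm $1$ vanishing at $b$ and $b'$. Then $|p(\omega)|\asymp\dist(\omega,\{b,b'\})$. On $C$, the function $\ell_\gamma/\theta$ is a trigonometric polynomial of degree $1$ and norm $\asymp1$ which is $O(\delta/\theta)$ at $b$ and $b'$. Hence it equals $cp+O(\delta/\theta)$ with $|c|\asymp1$. So the endpoints of every element of $B_\delta\cap\gamma B_\delta$ lie within $O(\delta/\theta)$ of $\{b,b'\}$, and therefore in $O(1/\theta)$ cells.
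\end{proof}

\section{Local analysis near the surface}

\begin{prop}\label{local}
We have
$$\|\phi\|_Y^2\ll\Big(1+\sup_{\delta\ge t^{-1/2}}\frac{\MM(\delta)}{\delta}\Big)\log t .$$
\end{prop}

We first split $\phi$ according to the angle $\delta$ at which it crosses $\Sigma$, as is usual for restriction estimates (see for example \cite{CHT}). We then compare each piece with a wave packet transform in the sense of \cite{CF}, defined intrinsically so that it commutes with the Hecke operators.

Assume that $t$ is large, and let $u$ be the pullback of $\phi$ to $\HH^3$. In this section $\delta$ runs over the numbers $2^kt^{-1/2}\le1$ with $k\ge0$, and
$$r=(t\delta)^{-1}\le t^{-1/2}\le\delta .$$
For an open interval $I$, give $H_0^1(I)$ the norm $\|g\|_+^2=\int(|g|^2+r^2|g'|^2)$. Write $\|w\|_I$ for the dual norm of a function $w$. Then $\|w\|_I\le\|w\|_{L^2(I)}$, and
\begin{equation}\label{dual}
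\|w\|_I^2\le\|w\|_\R^2=\frac1{2\pi}\int_\R\frac{|\hat w(\xi)|^2}{1+r^2\xi^2}\,d\xi\qquad(w\in L^2(\R)).
\end{equation}

\subsection{Separation of variables}

Use coordinates $(x,s)\in\Sigma\times\R$ on $\HH^3$, in which the metric is $\cosh^2s\,dx^2+ds^2$. Fix $\psi\in C_c^\infty(\Sigma)$ equal to $1$ on $Y$, and put $w_0=\psi(x)\,u\cosh s$. The eigenvalue equation becomes
\begin{equation}\label{pde}
\partial_s^2w_0+\Big(t^2+\frac{\Delta_\Sigma}{\cosh^2s}\Big)w_0=tw_1,\qquad
w_1=\frac{2\nabla\psi\cdot\nabla_xu+u\Delta_\Sigma\psi}{t\cosh s}.
\end{equation}
For a function $w(x,s)$ define
$$N_\delta(w)=\int_\Sigma\|w(x,\cdot)\|^2_{(-\delta,\delta)}\,dx .$$

\begin{lem}\label{step1}
$\|\phi\|_Y^2\ll\sum_\delta\delta^{-1}\big(N_\delta(w_0)+N_\delta(w_1)\big)$.
\end{lem}

\begin{proof}
Apply the Helgason transform in $x$. It is an isometry which turns $-\Delta_\Sigma$ into multiplication by a function $\nu\ge0$. At each point of the spectrum, \eqref{pde} becomes
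$$\tilde w_0''+V\tilde w_0=t\tilde w_1,\qquad V(s)=t^2-\nu\cosh^{-2}s .$$
Lemma \ref{ode} provides a value of $\delta$ and functions $m,g\in H_0^1(-\delta,\delta)$ such that $m''+Vm-g$ is the Dirac mass at $0$, and $\|g\|_+^2+t^2\|m\|_+^2\ll1/\delta$. Pairing the equation with $m$ gives $\tilde w_0(0)=t\int\tilde w_1m-\int\tilde w_0g$. So
$$|\tilde w_0(0)|^2\ll\sum_\delta\delta^{-1}\big(\|\tilde w_0\|^2_{(-\delta,\delta)}+\|\tilde w_1\|^2_{(-\delta,\delta)}\big),$$
where we have added the other values of $\delta$ by positivity. Now integrate over the spectrum. We have $\|w\|_I^2=\sum_n|\int we_n|^2$ for an orthonormal basis $(e_n)$ of $H^1_0(I)$, so Plancherel's theorem applies term by term. This gives the lemma.
\end{proof}

\subsection{Passage to the frame bundle}

Fix a smooth function $\chi_0$ equal to $1$ on $[0,2]$ and to $0$ on $[3,\infty)$. For $z\in\HH^3$ and $v,\xi\in T_z\HH^3$, put
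$$F_z(v)=\chi_0(|v|/r)\,u(\exp_zv),\qquad \Phi(z,\xi)=r^{-3/2}\int F_z(v)e^{-i\langle\xi,v\rangle}dv .$$
This construction commutes with isometries. Apply it to $u=\phi(\cdot,h)$ for each $h\in D_f^\times$. For $\rho>0$ set $f_\rho(g,h)=\Phi(z,\rho\xi)$, where $(z,\xi)$ is the unit tangent vector of $g$. Then $f_\rho$ is a function on $\tilde X$. It has the Hecke eigenvalues of $\phi$, since $T_\p$ acts only on $h$. Plancherel's theorem in $\xi$ gives $\int_0^\infty\|f_\rho\|^2\rho^2d\rho\ll1$. Hence for every $\delta'>0$,
\begin{equation}\label{lift}
\int_0^\infty\int_{B_{\delta'}}|f_\rho(g,1)|^2dg\,\rho^2d\rho\ll\MM(\delta').
\end{equation}

\begin{lem}\label{step2}
There is a constant $c\ge1$ such that for $w=w_0$ and $w=w_1$,
$$N_\delta(w)\ll\delta^2+\sum_{j\ge0}4^{-j}\MM(c2^j\delta).$$
\end{lem}

\begin{proof}
In both cases $w=au+t^{-1}\Xi u$, where the function $a$ and the vector field $\Xi$ are compactly supported in $x$ and have bounded derivatives for $|s|\le3$. Let $u^*(p)$ be the supremum of $|u|+t^{-1}|\nabla u|+t^{-2}|\nabla^2u|$ over the ball of radius $1/t$ around $p$. Interior elliptic estimates at scale $1/t$ give $u^*(p)^2\ll t^3\int_{B(p,2/t)}|u|^2$. So $u^*$ has $L^2$ norm $O(1)$ on bounded sets.

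Choose $\eta\in C_c^\infty(-1,1)$ with integral $1$. For $g\in H^1_0(-\delta,\delta)$ put $g_s=g\,\eta((\cdot-s)/r)$. Then $g=r^{-1}\int_{|s|\le2\delta}g_s\,ds$ and $r^{-1}\int\|g_s\|_+^2ds\ll\|g\|_+^2$. By the Cauchy--Schwarz inequality,
$$\|w(x,\cdot)\|^2_{(-\delta,\delta)}\ll r^{-1}\int_{|s|\le2\delta}\|w(x,\cdot)\|^2_{(s-r,s+r)}\,ds .$$
For $z=(x,s)$, write $v\in T_z\HH^3=T_x\Sigma\oplus\R$ as $(v',v_3)$, and put $\kappa_z(v)=(\exp^\Sigma_xv',\,s+v_3)$. The geodesic flow of $\Sigma$ preserves Liouville measure. So in an integral over $x$ we may replace $x$ by $\exp_x^\Sigma v'$ and average over $|v'|\le r$. This gives
\begin{equation}\label{window}
N_\delta(w)\ll r^{-3}\int_{\mathcal N}\int_{|v'|\le r}\|w\circ\kappa_z(v',\cdot)\|^2_{(-r,r)}\,dv'\,dz,
\end{equation}
where $\mathcal N$ is the part of a fixed compact set on which $|s|\le2\delta$.

In the chart $\kappa_z$ the Christoffel symbols are $O(|s|+|v|)$. For $z\in\mathcal N$ and $|v|\le2r$, the geodesic equation therefore gives $\dist(\kappa_zv,\exp_zv)\ll\delta r^2=r/t$. Moving the point by this amount, and then freezing the coefficients of $a+t^{-1}\Xi$ at $z$, we find
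$$w(\kappa_zv)=\big(a(z)+t^{-1}\partial_{\Xi(z)}\big)F_z(v)+O\big(r\,u^*(\exp_zv)\big).$$
The error contributes $O(r^2)=O(\delta^2)$ to \eqref{window}. For the main term we use \eqref{dual} and Plancherel's theorem in $v'$. The result is
\begin{equation}\label{phase}
N_\delta(w)\ll\delta^2+\int_{\mathcal N}\int\frac{1+|\xi|^2/t^2}{1+r^2\xi_3^2}\,|\Phi(z,\xi)|^2d\xi\,dz .
\end{equation}

For $|v|\le3r$, the Euclidean Laplacian $\Delta_v$ of $u\circ\exp_z$ differs from $(\Delta u)\circ\exp_z$ by $O((r^2t^2+rt)u^*)$. Derivatives of the cutoff contribute $O((r^{-2}+t/r)u^*)$. Hence $(\Delta_v+t^2)F_z=O(t^2\delta\,u^*\circ\exp_z)$, and
$$\int_{\mathcal N}\int\big(|\xi|^2/t^2-1\big)^2|\Phi(z,\xi)|^2d\xi\,dz\ll\delta^2 .$$
So we may restrict \eqref{phase} to $t/2\le|\xi|\le2t$.

In that range, suppose $r|\xi_3|\le2^j$. Then the unit vector $(z,\xi/|\xi|)$ is within $O(2^j\delta)$ of a vector tangent to $\Sigma$, so it comes from $B_{c2^j\delta}$. A dyadic decomposition in $r|\xi_3|$ and \eqref{lift} finish the proof.
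\end{proof}

There are $O(\log t)$ values of $\delta$, so Lemmas \ref{step1} and \ref{step2} prove Proposition \ref{local}.

\section{Global analysis}

We apply amplification directly to the mass of a set, as in the work of Bourgain and Lindenstrauss \cite{BL}. Let $f$ be as in the definition of $\MM$, and let $\mu$ be the measure $|f(g,1)|^2dg$ on $G$. Let $\PP$ be a set of primes with norms in $(L,2L]$, where $L\ge2$. Define
\begin{align*}
\Gamma_1&=\{\gamma\in D^\times/Z:\ \gamma\in U\alpha_\p U\alpha_\q^{-1}U\text{ for some }\p,\q\in\PP\},\\
\Gamma_2&=\{\gamma\in D^\times/Z:\ \gamma\in U\beta_\p\beta_\q U\text{ for some }\p,\q\in\PP\}.
\end{align*}
Here $\p=\q$ is allowed. Both sets are closed under inversion.

\begin{lem}\label{amp}
Let $W\subset\Omega$ be measurable.
\begin{enumerate}
\item If $\PP$ consists of all primes with norm in $(L,2L]$, then
$$A(L)^2\mu(W)^2\ll L\mu(W)+L^{-1}\sum_{\gamma\in\Gamma_1}\mu(W\cap\gamma W).$$
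\item If $\#\PP\gg L/\log L$ and $|\lambda(\p)|\le1/2$ for all $\p\in\PP$, then
$$\mu(W)^2\ll L^\eps\Big(L^{-1}\mu(W)+L^{-4}\sum_{\gamma\in\Gamma_2}\mu(W\cap\gamma W)\Big).$$
\end{enumerate}
\end{lem}

\begin{proof}
Put $f_W(g)=f(g,1)1_W(g)$ and $\Psi(g,h)=\sum_{\gamma\in D^\times/Z}f_W(\gamma g)1_U(\gamma h)$. Unfolding gives $\langle f,\Psi\rangle=\mu(W)$. If $\mathcal A$ is a Hecke operator with $\mathcal Af=\Lambda f$, then
$$|\Lambda|^2\mu(W)^2=|\langle f,\mathcal A^*\Psi\rangle|^2\le\langle\mathcal A\mathcal A^*\Psi,\Psi\rangle .$$
Unfolding again, for any $a\in D_f^\times$,
$$|\langle[a]\Psi,\Psi\rangle|\le\sum_{\gamma^{-1}\in UaU}\int_G|f_W(\gamma g)f_W(g)|dg\le\frac12\sum_{\gamma^{-1}\in UaU}\big(\mu(W\cap\gamma W)+\mu(W\cap\gamma^{-1}W)\big).$$
For $a=1$ this is $O(\mu(W))$, since $(D^\times\cap U)/Z$ is discrete in $G$.

For (1), take $\mathcal A=\sum_\PP c_\p T_\p$ with $|c_\p|=1$ and $\Lambda=A(L)$. By \eqref{hecke}, $\mathcal A\mathcal A^*$ is $O(L)$ times the identity plus a combination of the double cosets defining $\Gamma_1$, each with coefficient $O(L^{-1})$.

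For (2), take $\mathcal A=\sum_\PP R_\p$. By \eqref{hecke}, $R_\p$ has eigenvalue $|\lambda(\p)|^2-1-q^{-1}\le-3/4$ on $f$, so $|\Lambda|\gg L/\log L$. By \eqref{Rsq},
$$\mathcal A^2\le4\,\#\PP+2\sum_\p R_\p'+\sum_{\p\ne\q}R_\p R_\q .$$
The last two sums involve the double cosets defining $\Gamma_2$, each with coefficient $O(L^{-2})$.
\end{proof}

We will mostly combine this lemma with the inequality
\begin{equation}\label{schur}
\sum_{\gamma\in\Gamma_i}\mu(W\cap\gamma W)\le\mu(W)\,\sup_{g\in\Omega}\#\{\gamma\in\Gamma_i:\gamma g\in W\}.
\end{equation}

\section{Counting Hecke returns}

\subsection{Returns of the first amplifier}

Up to logarithms, one expects $L^4$ elements of $\Gamma_1$ in a bounded part of $G$, and $B_{1/L}$ has volume about $L^{-2}$. So the following bound has the size predicted by volume.

\begin{prop}\label{count1}
Uniformly for $g\in\Omega$, we have $\#\{\gamma\in\Gamma_1:\gamma g\in B_{1/L}\}\ll L^{2+\eps}$.
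\end{prop}

We deduce it from a lattice point estimate. Its proof adapts the system of inequalities of \cite[Section 5]{EMM} to a product of two copies of $\mathrm{SL}_2(\R)$. We work at the critical exponent, where the averaging operators do not contract. It suffices that they lose a constant independent of the step length.

\begin{lem}\label{lattice}
Let $\iota$ lie in a fixed compact set of $\C$-linear isomorphisms $M_2(\C)\to\C^2\oplus\C^2$, and write $\iota(x)=((z_1,w_1),(z_2,w_2))$. The number of $x\in\OO$ such that $\nrd x$ is $O(1)$ at every real place and
$$0<|w_j|\ll L^{1/2},\qquad\dist(z_j/w_j,[0,1])\ll1/L\qquad(j=1,2)$$
is $O(L^{2+\eps})$.
\end{lem}

\begin{proof}
Fix a large integer $b$, to be chosen in terms of $\eps$. For $0\le k<b$, let $g_k\in\mathrm{SL}_2(\R)$ be the map $(z,w)\mapsto b^{-1/2}(bz-kw,\,w)$. For a unit vector $v=(z,w)\in\C^2$,
\begin{equation}\label{onestep}
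\frac1b\sum_k\|g_kv\|^{-2}=\sum_k\frac1{|bz-kw|^2+|w|^2}\ll1
\end{equation}
with an absolute constant. Indeed, if $|w|\ge|z|/2$ the sum is $\ll\sum_k(1+|bz/w-k|^2)^{-1}$, and otherwise each term is $O(b^{-2})$.

For $\mathbf k=(k_1,k_2)$ let $h_{\mathbf k}=(g_{k_1},g_{k_2})$ act on $\C^2\oplus\C^2$. Write $\mathbb E$ for the average over the $b^2$ values of $\mathbf k$. Under either factor $\mathrm{SL}_2(\R)$, the space $\bigwedge^i(\C^2\oplus\C^2)$ is an orthogonal sum of trivial and standard representations. Apply \eqref{onestep} to the largest component of a vector, for one factor after the other. We get an absolute constant $c_1\ge1$ with
\begin{equation}\label{wedge}
\mathbb E\,\|h_{\mathbf k}\zeta\|^{-2}\le c_1\|\zeta\|^{-2}\qquad\text{for all nonzero }\zeta\in\textstyle\bigwedge^i(\C^2\oplus\C^2).
\end{equation}

For $h\in\mathrm{SL}_2(\R)^2$, give $D\otimes_\Q\R$ the Euclidean norm
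$$\|x\|_h^2=\|h\iota(x)\|^2+\sum_{v\text{ real}}\nrd(x)_v .$$
For an $E$-subspace $J\subset D$, let $d_h(J)$ be the covolume of $J\cap\OO$ in $J\otimes_\Q\R$, with $d_h(0)=1$. Let $a_i(h)$ be the maximum of $1/d_h(J)$ over the subspaces of dimension $i$. We need three facts.
\begin{enumerate}
\item[(i)] If $\zeta$ spans the top exterior power of $\iota(J\otimes_E\C)$, then $d_h(J)=d_1(J)\|h\zeta\|^2/\|\zeta\|^2$. This holds because $h$ changes the metric only at the complex place, and acts $\C$-linearly there.
\item[(ii)] $d_h(J\cap J')\,d_h(J+J')\le d_h(J)\,d_h(J')$. This holds for rational subspaces of any Euclidean lattice \cite[Lemma 5.6]{EMM}.
\item[(iii)] The number of $x\in\OO$ with $\|x\|_h\le R$ is $O_R(\max_ia_i(h))$. To see this, let $J$ be the $E$-span of these $x$. Multiplying them by an integral basis of $E$, we find a $\Q$-basis of $J$ in $\OO$ with lengths $O(R)$. So $J\cap\OO$ has a fundamental domain of diameter $O(R)$, and the count is $O_R(1/d_h(J))$.
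\end{enumerate}

Choose $\Theta=\Theta(b)$ such that replacing $h$ by $h_{\mathbf k}h$ changes each $d_h(J)$ by a factor between $\Theta^{-1}$ and $\Theta$. Let $1\le i\le3$, and let $J$ attain $a_i(h)$. Suppose first that $d_h(J')>\Theta^2d_h(J)$ for every other $J'$ of dimension $i$. Then $J$ attains $a_i(h_{\mathbf k}h)$ for every $\mathbf k$, and (i) and \eqref{wedge} give $\mathbb E\,a_i(h_{\mathbf k}h)\le c_1a_i(h)$. Otherwise (ii) gives $a_i(h)^2\le\Theta^2a_{i-j}(h)a_{i+j}(h)$ for some $j\ge1$. In both cases
$$\mathbb E\,a_i(h_{\mathbf k}h)\le c_1a_i(h)+\Theta^2\max_{j\ge1}\sqrt{a_{i-j}(h)a_{i+j}(h)} .$$

Put $\kappa=1/(3\Theta^2)$ and $a=\sum_{i=0}^4\kappa^{i(4-i)}a_i$. The value of $i(4-i)$ exceeds the mean of its values at $i\pm j$ by $j^2$. So $\kappa^{i(4-i)}\sqrt{a_{i-j}a_{i+j}}\le\kappa a$. Since $a_0$ and $a_4$ are constant, we conclude that
\begin{equation}\label{margulis}
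\mathbb E\,a(h_{\mathbf k}h)\le(c_1+1)\,a(h).
\end{equation}

Choose $n$ with $b^{n-1}<L\le b^n$. The products of $n$ of the $g_k$ are the maps
$$(z,w)\mapsto b^{-n/2}(b^nz-kw,\,w),\qquad0\le k<b^n .$$
If $x$ is counted in the lemma, there are $k_1,k_2$ in this range with $b^nz_j/w_j-k_j=O(b)$. So $\|x\|_h\ll_b1$ for one of the $b^{2n}$ products $h$ of $n$ of the $h_{\mathbf k}$. By (iii) and $n$ applications of \eqref{margulis}, the number of $x$ is
$$\ll_b b^{2n}(c_1+1)^na(1)\ll_bL^{2+\log(c_1+1)/\log b}.$$
As $c_1$ does not depend on $b$, the lemma follows by taking $b$ large.
\end{proof}

\begin{proof}[Proof of Proposition \ref{count1}]
Let $\gamma\in\Gamma_1$ belong to the pair $\p,\q$. Then $\gamma\in\q^{-1}\OO$, and $\nrd\gamma$ generates $\p\q^{-1}$. If $e\gamma\in\Gamma_1$ with $e\in E^\times$, comparison of reduced norms shows that $(e)$ is $(1)$ or $\q\p^{-1}$. So a line $E^\times\gamma$ contains $O(1)$ elements of $\Gamma_1$, and it suffices to count lines.

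Multiply $\gamma$ by an element of $\q$ of norm $\asymp L$. We get $x\in\OO$ with $|\N_{E/\Q}\nrd x|\asymp L^2$. By Dirichlet's unit theorem, we may multiply $x$ by a unit so that $\nrd x\asymp1$ at all real places. Then $|\det x|\asymp L$ in $M_2(\C)$. If $\gamma g\in B_{1/L}$, then $\gamma$ is bounded in $G$, so the entries of $x$ are $O(L^{1/2})$.

Lift $g$ and $g_0$ to $\mathrm{SL}_2(\C)$. The two columns of $g_0^{-1}xg$ represent points of $\mathbb P^1(\C)$ within $O(1/L)$ of $\mathbb P^1(\R)$. Three translates of $[0,1]$ under $\mathrm{SL}_2(\mathbb Z)$ cover $\mathbb P^1(\R)$. Applying one of three fixed matrices to each column, we see that $x$ is counted in Lemma \ref{lattice} for one of nine choices of $\iota$.
\end{proof}

\subsection{Returns of the second amplifier}

Here we use a Liouville inequality, of the kind that separates rational points on a sphere.

\begin{lem}\label{sep}
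Fix a unit $e$ of $E$. Let $\m,\m'$ be integral ideals of norm at most $M$. If $\gamma\in\m^{-1}\OO$ and $\gamma'\in\m'^{-1}\OO$ are distinct and both have reduced norm $e$, then $\|\gamma-\gamma'\|\gg M^{-1/2}$ in $M_2(\C)$.
\end{lem}

\begin{proof}
The number $y=\nrd(\gamma-\gamma')=2e-\operatorname{trd}(\gamma\bar\gamma')$ lies in $(\m\m')^{-1}$. It is nonzero because $D$ is a division algebra. It is bounded at the real places because $\nrd$ is positive definite there. Hence
$$M^{-2}\le|\N_{E/\Q}\,y|\ll|\det(\gamma-\gamma')|^2\ll\|\gamma-\gamma'\|^4 .\qedhere$$
\end{proof}

An element of $\Gamma_2$ lies in $(\p\q)^{-1}\OO$, and its reduced norm is a unit. Since the squares of $Z$ have finite index in the unit group, we choose representatives for $\Gamma_2$ with reduced norms in a fixed finite set. Taking $M=4L^2$ gives the following.

\begin{cor}\label{count2}
A ball of radius $1/L$ in a fixed compact subset of $G$ contains $O(1)$ elements of $\Gamma_2$.
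\end{cor}

\subsection{Closed surfaces}

Suppose that $\Sigma$ projects to a closed surface in $X$. By \cite[Section 9.5]{MR}, the field $F=E\cap\R$ has index $2$ in $E$, and $D=D_0\otimes_FE$ for a quaternion algebra $D_0$ over $F$ with $D_0\otimes_F\R=g_0M_2(\R)g_0^{-1}$. Let $\sigma$ be the nontrivial automorphism of $E/F$, acting on $D$ through the second factor. It extends to an automorphism of $G$ that fixes $H=g_0\mathrm{PGL}_2(\R)g_0^{-1}$ pointwise. Following \cite{SS}, we use only one prime from each conjugate pair.

\begin{prop}\label{count3}
Suppose that $L$ is large, $\PP\cap\sigma\PP=\emptyset$ and $\delta\ge L^{-2}$. Then uniformly for $g\in\Omega$,
$$\#\{\gamma\in\Gamma_2:\gamma g\in B_\delta\}\ll\delta^2L^6 .$$
\end{prop}

\begin{proof}
The elements of $G$ with both endpoints on $C$ form the set $\bigcup_{|y|=1}Hg_0\diag(y,1)$. So if $\gamma g\in B_\delta$, the point $H\gamma$ of the $3$-manifold $H\backslash G$ lies within $O(\delta)$ of the curve $y\mapsto Hg_0\diag(y,1)g^{-1}$. This neighborhood is covered by $O(\delta^2L^6)$ balls of radius $L^{-2}$.

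The smooth map $H\gamma\mapsto\sigma(\gamma)^{-1}\gamma$ sends each of them into a ball of radius $O(L^{-2})$ in $G$. For $\gamma\in\Gamma_2$, the element $\sigma(\gamma)^{-1}\gamma$ of $D$ has reduced norm in a fixed finite set of units. It lies in $\m^{-1}\OO$, where $\m$ is $\p\q\,\sigma(\p\q)$ times a fixed ideal. By Lemma \ref{sep} with $M\asymp L^4$, it takes $O(1)$ values on each ball.

It remains to show that each value comes from $O(1)$ of the elements being counted. If $\gamma_1$ and $\gamma_2$ give the same value, then $\beta=\gamma_2\gamma_1^{-1}$ is fixed by $\sigma$. At every finite place not in $\PP$, including those in $S$, it lies in the completion of $\OO$. For $\p\in\PP$ we have $\sigma\p\notin\PP$, so $\beta=\sigma(\beta)\in\sigma(\OO_{\sigma\p})$. This equals $\OO_\p$ because $L$ is large. Thus $\beta\in\OO$. It is bounded at all infinite places, so it has $O(1)$ possible values.
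\end{proof}

\section{Mass near a geodesic plane}

\begin{prop}\label{mass}
\begin{enumerate}
\item For $L\ge2$, we have $A(L)^2\MM(1/L)\ll L^{1+\eps}$.
\item For $\delta\le1$, we have $\MM(\delta)\ll\delta^{1/2-\eps}$.
\item If $\Sigma$ projects to a closed surface, then $\MM(\delta)\ll\delta^{2/3-\eps}$ for $\delta\le1$.
\end{enumerate}
\end{prop}

In part (2) we treat heavy and light tubes by separate amplifications. This device is due to Hou \cite{Hou}, who applies it to geodesic beams.

\begin{proof}
Part (1) follows from Lemma \ref{amp}(1), \eqref{schur} and Proposition \ref{count1}.

For the other parts we may assume that $\delta$ is small. Let $L\le1/\delta$ be large, and take any set of $\gg L/\log L$ primes with norms in $(L,2L]$. If at least half of them have $|\lambda(\p)|>1/2$, then $A(L)\gg L/\log L$, and (1) gives
\begin{equation}\label{easy}
\MM(\delta)\le\MM(1/L)\ll L^{-1+\eps}.
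\end{equation}
Otherwise those with $|\lambda(\p)|\le1/2$ form a set $\PP$ to which Lemma \ref{amp}(2) applies. For each $L$ used below, \eqref{easy} already gives the required bound. So we may assume the second alternative.

For (3), take $L=\delta^{-2/3}$. Only $O(L^{1/2})$ primes of norm at most $2L$ are fixed by $\sigma$, so we can start from a set containing no prime together with its conjugate. Lemma \ref{amp}(2), \eqref{schur} and Proposition \ref{count3} give
$$\mu(B_\delta)\ll L^\eps(L^{-1}+\delta^2L^2)\ll\delta^{2/3-\eps}.$$

For (2), call a tube heavy if its mass exceeds $\delta^{3/2}\mu(B_\delta)$, and light otherwise. One of the two kinds carries at least half of $\mu(B_\delta)$. Let $W$ be the union of the tubes of that kind.

Suppose they are heavy, and take $L=1/\delta$. There are at most $\delta^{-3/2}$ heavy tubes. By Lemma \ref{geom}(1), for $g\in\Omega$ the set $Wg^{-1}$ is covered by $O(\delta^{-7/2})$ balls of radius $1/L$. Lemma \ref{amp}(2), \eqref{schur} and Corollary \ref{count2} give
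$$\mu(W)\ll\delta^{-\eps}(\delta+\delta^4\delta^{-7/2})\ll\delta^{1/2-\eps}.$$

Suppose they are light, and take $L=\delta^{-1/2}$. Each light tube has mass at most $L^{-3}\mu(B_\delta)\le2L^{-3}\mu(W)$. By Lemma \ref{geom}(3),
$$\mu(W\cap\gamma W)\ll\mu(W)\min\big(1,\,L^{-3}\theta(\gamma)^{-2}\big).$$
Only $\gamma\in\Omega\Omega^{-1}$ contribute. For $1/L\le\theta\ll1$, the number of these in $\Gamma_2$ with $\theta(\gamma)\le\theta$ is $O(\theta^3L^6)$, by Lemma \ref{geom}(2) and Corollary \ref{count2}. Summing over dyadic $\theta$,
$$\sum_{\gamma\in\Gamma_2}\mu(W\cap\gamma W)\ll\mu(W)\Big(L^3+\sum_{1/L\le\theta\ll1}\theta L^3\Big)\ll L^3\mu(W).$$
Lemma \ref{amp}(2) now gives $\mu(W)\ll L^{-1+\eps}\ll\delta^{1/2-\eps}$.
\end{proof}

\section{Lower bounds for Hecke eigenvalues}

Proposition \ref{mass}(1) gives $\MM(\delta)\ll\delta^{1-\eps}$ when $A(1/\delta)$ has its expected size. Iwaniec and Sarnak \cite{IS} observed that such lower bounds improve amplification, and Jung \cite{Jung} used them for almost all forms. We obtain them from the explicit formula and Linnik's density lemma.

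Let $\pi$ be the cuspidal representation of $\mathrm{GL}_2$ over $E$ attached to $\phi$ by the Jacquet--Langlands correspondence. Its central character lies in a fixed finite set of characters of finite order, and its conductor is bounded. By Gelbart and Jacquet \cite{GJ}, $L(s,\pi\times\tilde\pi)=\zeta_E(s)L(s,\Ad\pi)$ with $L(s,\Ad\pi)$ entire, and one of the following holds.
\begin{enumerate}
\item[(i)] $\Ad\pi=\tau$ is cuspidal on $\mathrm{GL}_3$.
\item[(ii)] $\Ad\pi=\chi\boxplus\tau$, with $\chi$ a quadratic character unramified outside $S$ and $\tau$ cuspidal on $\mathrm{GL}_2$.
\end{enumerate}
The remaining possibility, a sum of three quadratic characters, would force $t=0$. The analytic conductors of $\pi$ and $\tau$ are $t^{O(1)}$.

\begin{defn}
For $R\ge1$, we call $\phi$ \emph{$R$-exceptional} if $L(s,\Ad\pi)$ has a zero in the disc $|s-1|\le R/\log t$.
\end{defn}

\begin{lem}\label{lower}
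Let $0<a<b\le1$. There is $R$ with the following property. If $t$ is large and $\phi$ is not $R$-exceptional, then $A(L)\gg L(\log t)^{-2}$ for some $L\in[t^a,t^b]$.
\end{lem}

\begin{proof}
Let $\Pi$ be $\pi$ or $\tau$. The Dirichlet series $-L'/L(s,\Pi\times\tilde\Pi)$ has nonnegative coefficients \cite{HR}. So the Hadamard factorization \cite[Theorem 5.6]{IK} gives, for $0<r\le1$,
\begin{equation}\label{hadamard}
\sum_{\p}\frac{|\lambda_\Pi(\p)|^2\log\N\p}{\N\p^{1+r}}+\sum_\rho\Re\frac1{1+r-\rho}\le\frac1r+O(\log t).
\end{equation}
Here $\rho$ runs over the nontrivial zeros of $L(s,\Pi\times\tilde\Pi)$, and all terms on the left are nonnegative.

Take $\Pi=\tau$ and $r=1/\log t$. Since $|\lambda(\p)|^2\le2+|\lambda_\tau(\p)|$, we get
\begin{equation}\label{fourth}
\sum_{L<\N\p\le2L}|\lambda(\p)|^4\ll L\log t\qquad(2\le L\le t).
\end{equation}
Taking $\Pi=\pi$ shows that $L(s,\Ad\pi)$ has $O(1+r\log t)$ zeros with $|\rho-1|\le r$, for $r<1$. For $r\ge1$ the number is $O(r\log rt)$, trivial zeros included.

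Fix $h\in C_c^\infty(a,b)$ with $h\ge0$ and $\int h=1$, and put $\hat h(z)=\int h(x)e^{zx}dx$. Then $\hat h(z)\ll|z|^{-2}$ for $\Re z\le0$. The explicit formula for $L(s,\Ad\pi)$ reads
$$\sum_\p\big(|\lambda(\p)|^2-1\big)\frac{\log\N\p}{\N\p}\,h\Big(\frac{\log\N\p}{\log t}\Big)=-\log t\sum_\rho\hat h\big((\rho-1)\log t\big)+O(1),$$
where $\rho$ runs over all zeros. The higher prime powers are included in $O(1)$, because the Satake parameters of $\pi$ are at most $\N\p^{1/9}$ in absolute value \cite{KS}.

Suppose that $\phi$ is not $R$-exceptional. A dyadic summation using the zero counts above shows that the sum over $\rho$ is $O_h(1/R+1/\log t)$. Take $R$ large and apply the prime ideal theorem. This gives
$$\sum_\p|\lambda(\p)|^2\frac{\log\N\p}{\N\p}\,h\Big(\frac{\log\N\p}{\log t}\Big)\ge\frac12\log t .$$
So some $L\in[t^a,t^b]$ satisfies $\sum_{L<\N\p\le2L}|\lambda(\p)|^2\gg L/\log t$. By H\"older's inequality and \eqref{fourth}, this sum is $\ll A(L)^{2/3}(L\log t)^{1/3}$. The lemma follows.
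\end{proof}

\begin{lem}\label{few}
An orthonormal system of Hecke--Maass forms contains $O_R(\log\log T)$ $R$-exceptional forms with $t\le T$, for $T\ge10$.
\end{lem}

\begin{proof}
We use the log-free zero density estimate of Thorner and Zaman \cite[Theorem 1.2]{TZ}. Consider the cuspidal representations of $\mathrm{GL}_n$ over $E$ with analytic conductor at most $Q$ and unitary central character trivial on the diagonal positive reals. For $0\le\varsigma\le1$, their $L$-functions have altogether $O_{n,E}(Q^{10^7n^4(1-\varsigma)})$ zeros with $\Re s>\varsigma$ and $|\operatorname{Im}s|\le1$.

It suffices to show that for large $T$ there are $O_R(1)$ exceptional forms with $T^{1/2}<t\le T$. For such a form, $L(s,\Ad\pi)$ has a zero within $2R/\log T$ of $1$. The finitely many functions $L(s,\chi)$ have no zero there, so it is a zero of $L(s,\tau)$. The estimate with $Q=T^{O(1)}$ and $\varsigma=1-3R/\log T$ leaves $O_R(1)$ choices for $\tau$, and hence for $\Ad\pi$.

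By Ramakrishnan \cite[Theorem 4.1.2]{Ram}, $\Ad\pi$ determines $\pi$ up to a twist. The twisting character is unramified outside $S$, and its square lies in a fixed finite set. So there are $O_R(1)$ choices for $\pi$. By multiplicity one and uniform admissibility at the primes of $S$, each $\pi$ accounts for a space of forms on $X$ of bounded dimension.
\end{proof}

\section{Conclusion}

We now return to $\|\phi\|_Y$. By Proposition \ref{local}, a bound $\MM(\delta)\ll\delta^{a-\eps}$ with $a\le1$ gives $\|\phi\|_Y\ll t^{(1-a)/4+\eps}$. The values $a=1$, $1/2$ and $2/3$ lead to the three rows of the table in the introduction.

\begin{theo}\label{main}
Suppose that
\begin{enumerate}
\item[(i)] $X$ is a compact congruence arithmetic hyperbolic $3$-orbifold as in Subsection \ref{setup};
\item[(ii)] $\phi$ is an $L^2$-normalized Hecke--Maass form on $X$ with spectral parameter $t\ge2$;
\item[(iii)] $Y$ ranges over all totally geodesic discs of radius $1$, and $\eps>0$.
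\end{enumerate}

(1) There is $R=R(X,\eps)$ such that
$$\sup_Y\|\phi\|_Y\ll_{X,\eps}t^\eps$$
unless $\phi$ is $R$-exceptional. In an orthonormal basis of Hecke--Maass forms, this bound holds for all but $O_{X,\eps}(\log\log T)$ of the forms with $t\le T$.

(2) For every $\phi$,
$$\sup_Y\|\phi\|_Y\ll_{X,\eps}t^{1/8+\eps}.$$

(3) For every $\phi$ and every closed immersed totally geodesic surface $Y_0$ in $X$,
$$\|\phi\|_{L^2(Y_0)}\ll_{X,Y_0,\eps}t^{1/12+\eps}.$$
\end{theo}

\begin{proof}
Parts (2) and (3) follow from Propositions \ref{local} and \ref{mass}. For (3) we cover $Y_0$ by finitely many discs.

For (1), let $\eta>0$ be small. Choose $R$ so that Lemma \ref{lower} applies to each of the finitely many intervals $[j\eta,(j+1)\eta]\subset(0,1]$ with $j$ an integer. Let $t$ be large, let $\phi$ not be $R$-exceptional, and let $\delta\ge t^{-1/2}$.

If $1/\delta\le t^{2\eta}$, then $\MM(\delta)/\delta\ll t^{2\eta}$ trivially. Otherwise Lemma \ref{lower} gives $L\in[t^{-2\eta}/\delta,\,1/\delta]$ with $A(L)\gg L(\log t)^{-2}$. By Proposition \ref{mass}(1),
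$$\MM(\delta)\le\MM(1/L)\ll L^{-1+\eta}(\log t)^4\ll\delta\,t^{3\eta}.$$
Proposition \ref{local} gives $\|\phi\|_Y^2\ll t^{4\eta}$. Take $\eta\le\eps/2$, and count the exceptions by Lemma \ref{few}.
\end{proof}

\begin{cor}\label{KN}
Let $\mathcal T$ be the $t^{-1/2}$-neighborhood of a geodesic segment of length $1$ in $X$. Uniformly in $\mathcal T$, we have $\|\phi\|_{L^2(\mathcal T)}\ll t^{-1/8+\eps}$ for every $\phi$, and $\|\phi\|_{L^2(\mathcal T)}\ll t^{-1/4+\eps}$ outside the exceptional set of Theorem \ref{main}(1).
\end{cor}

\begin{proof}
Choose a geodesic meeting the segment at a right angle. The planes orthogonal to it foliate $\HH^3$, and one of them contains the segment. So $\mathcal T$ meets only the leaves whose parameter lies in an interval of length $O(t^{-1/2})$. Integrating over these leaves gives $\|\phi\|^2_{L^2(\mathcal T)}\ll t^{-1/2}\sup_Y\|\phi\|_Y^2$.
\end{proof}

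\begin{rem}
One may also start from a congruence subgroup of the norm one group of $D$. The quotient is then covered by a component of some $X$. Pull a Hecke eigenfunction back to this component and extend it by zero. The result is an eigenfunction of the $R_\p$, so it is a combination of Hecke--Maass forms on $X$ with a common adjoint lift. There are $O(1)$ of these, as in Lemma \ref{few}. So Theorem \ref{main} applies in that setting too.
\end{rem}

\appendix
\section{A test function for the normal equation}

We keep the notation $r=(t\delta)^{-1}$ and $\|\cdot\|_+$ of Section 3.

\begin{lem}\label{ode}
Let $\nu\ge0$ and $V(s)=t^2-\nu\cosh^{-2}s$. There are a number $\delta=2^kt^{-1/2}\le1$, with $k\ge0$ an integer, and functions $m,g\in H^1_0(-\delta,\delta)$ such that $m''+Vm-g$ is the Dirac mass at $0$ and
$$\|g\|_+^2+t^2\|m\|_+^2\ll1/\delta .$$
The implied constant is absolute.
\end{lem}

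\begin{proof}
Put $e=t^2-\nu$, so that $V=e+\nu\tanh^2s$. Fix $\chi_1\in C_c^\infty(-1,1)$ equal to $1$ near $0$, and write $\chi(s)=\chi_1(s/\delta)$.

Suppose first that $e>t$. Choose $\delta$ with $t^2\delta^2\le e<4t^2\delta^2$. On $[0,\delta]$ the function $V$ is nondecreasing, and $V\asymp r^{-2}$. Let $y$ solve $y''+Vy=0$ with $y(0)=0$ and $y'(0)=1$. Then
$$\big(y^2+y'^2/V\big)'=-y'^2V'/V^2\le0 .$$
So $y\ll r$, $y'\ll1$ and $y''\ll1/r$ on $[0,\delta]$. For $s\ge0$ put
$$m=y\chi,\qquad g=2y'\chi'+y\chi'',$$
and let both vanish for $s<0$. The jump of $m'$ at $0$ produces the Dirac mass. Since $r\le\delta$, we have $|m|+r|m'|\ll r$ and $|g|+r|g'|\ll1/\delta$. As $t^2r^2\delta=1/\delta$, the bound follows.

Now suppose that $e\le t$. Take $\delta=r=t^{-1/2}$, and put
$$\kappa=(2t-e)^{1/2}\ge t^{1/2},\qquad y=-\frac{\exp(-\kappa|s|)}{2\kappa}.$$
Then $y''-\kappa^2y$ is the Dirac mass at $0$. So the required identity holds with
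$$m=y\chi,\qquad g=(2t+\nu\tanh^2s)\,m+2y'\chi'+y\chi'' .$$
We have $\nu\le t^2+\kappa^2\le2t\kappa^2$, so that $\nu\tanh^2s\le2t(\kappa s)^2$. On the support of $\chi'$ we have $|s|\asymp\delta$, so that $\kappa\delta\ll\exp(\kappa|s|/2)$ there. It follows that
$$t|m|+|g|\ll\frac t\kappa\exp(-\kappa|s|/2),\qquad t|m'|+|g'|\ll t\exp(-\kappa|s|/2).$$
Hence $\|g\|_+^2+t^2\|m\|_+^2\ll t^2\kappa^{-3}+t\kappa^{-1}\ll t^{1/2}=1/\delta$.
\end{proof}

\end{document}
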